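\documentclass[a4paper,12pt]{article}
\usepackage{enumerate,theorem}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[height=22.5cm,width=15cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\parag}[1]{\paragraph{\sc{#1.}}}
\newcommand{\fin}{\hfill$\blacksquare$\par\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
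\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{Logarithmic resolution by orbifolds and the product rule}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\parag{Abstract} We attach to every ideal on a complex variety a logarithmic resolution by a smooth Deligne--Mumford stack with normal crossings boundary. The construction commutes with smooth morphisms and with cartesian products of arbitrary singular factors. Its main ingredient is a canonical way to extend an orbifold logarithmic resolution given over an open set. We also prove that any construction with these properties must produce non-abelian stabilizers. So it cannot be carried out with varieties, nor with weighted blow-ups.

\parag{AMS classification} 14 E 15 - 14 A 20 - 14 B 05 - 14 L 24 - 32 S 45.

\parag{Key words} Logarithmic resolution - Normal crossings - Cartesian products - Orbifolds - Frame bundle - Partial desingularization of quotients.

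\section*{Introduction}

The product of two logarithmic resolutions is a logarithmic resolution. Can one {\bf choose} such a resolution for every ideal on every variety, by a local rule, so that the choice for a product is the product of the choices?

The canonical versions of Hironaka's theorem commute with smooth morphisms ([B-M.08], [K.07]), hence with products by a smooth factor carrying the unit ideal. With two singular factors there is an obstruction. Using the square of a quadratic cone, Koll\'ar points out in [K.07, 3.4.4] that a functorial resolution with simple normal crossings boundary cannot commute with products. The iterated Nash transforms and Yasuda's flag higher Nash blow-ups do commute with products and with smooth morphisms [Y.06]. But they are not designed to control a boundary, and the Nash iteration does not always lead to a smooth variety [C-D-L-L.24].

Even the simplest instance of the product rule is delicate. If the origin of the line is left alone, then every normal crossings divisor has to be left alone. The pinch point shows that this is impossible with varieties (see [K.08] and [B-B-R.22]). Resolutions which preserve normal crossings have recently been obtained with Deligne--Mumford stacks, by means of the weighted blow-ups of [A-T-W.24]; see [A-T.26] and [W.26]. These works are the closest to ours. They also preserve non-normal normal crossings {\em varieties}, which we do not try to do.

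Our main result, Theorem \ref{main} (made precise in Theorem \ref{precise}), gives a logarithmic resolution by orbifolds satisfying the {\bf product rule for all varieties and all ideals}. To our knowledge this was not known even for divisors in smooth varieties. Two further results are proved on the way:
\begin{itemize}
\item A polarized orbifold logarithmic resolution given over an open set has a canonical extension, compatible with \'etale morphisms (Theorem \ref{extension}).
\item Any local resolution with normal crossings boundary which obeys the product rule has {\bf non-abelian} stabilizers, in dimension at most $7$ (Theorem \ref{nonab}). In particular no algorithm based on weighted blow-ups can give our theorem.
\end{itemize}

The proof is an induction on the dimension. The product rule dictates the resolution on the open set where the variety is locally a product. We check that the local prescriptions agree, and then we extend.

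For the agreement we adapt to varieties with a boundary the Krull--Schmidt theory of singularities, which is due to Ephraim [E.76] and to Hauser and M\"uller [H-M.90]. For the extension we apply the partial desingularization of Kirwan [Ki.85] and of Edidin and Rydh [E-R.21] to a frame bundle. The use of geometric invariant theory to compactify Deligne--Mumford stacks is known, see [Kr.09]. What we add is \'etale functoriality and the control of the boundary, which we encode by reflections of order $7$. The last section contains the examples which force the stabilizers.

\section{Definition of orbifold models}

\parag{Conventions and Notations}
\begin{itemize}
\item A variety is a reduced separated scheme of finite type over $\C$, possibly reducible. Points are closed unless we say otherwise.
\item A divisor has normal crossings if it is \'etale locally a union of coordinate hyperplanes. It has simple normal crossings if, in addition, its components are smooth.
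\item For ideals $I$ on $X$ and $I'$ on $X'$, we write $I\boxtimes I'$ for the product of their inverse images on $X\times X'$.
\item A {\bf pair} $(X,Z)$ is a normal variety $X$ with a nowhere dense closed subset $Z\supset\Sing X$. Products are defined by
$$(X,Z)\times(X',Z'):=\big(X\times X',\ (Z\times X')\cup(X\times Z')\big).$$
An \'etale (or smooth) morphism of pairs is an \'etale (or smooth) morphism $f:X'\to X$ with $Z'=f^{-1}(Z)$. Germs of pairs are taken in the \'etale topology.
\end{itemize}

\begin{defn}\label{model}
A {\bf model} of a pair $(X,Z)$ is a triple $\fM=(Y,\Delta,\Lambda)$ of the following kind.
\begin{enumerate}[i)]
\item $Y$ is a normal variety with a proper morphism $\pi:Y\to X$ which is an isomorphism over $X\setminus Z$.
\item $\Delta$ is an effective Weil divisor with support $\pi^{-1}(Z)$. Each point of $Y$ has an \'etale neighbourhood in common with the origin of a quotient $\C^n/\Gamma$, where the finite group $\Gamma\subset GL_n(\C)$ preserves $H=\{x_1\cdots x_r=0\}$ and acts freely outside $H$. On this neighbourhood the support of $\Delta$ corresponds to $H/\Gamma$, and its coefficients are the ramification indices of $\C^n\to\C^n/\Gamma$.
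\item $\Lambda$ is an effective $\mathbb{Q}$-Cartier $\mathbb{Q}$-divisor supported over $Z$, and $-\Lambda$ is $\pi$-ample.
\end{enumerate}
\end{defn}

We identify models which are isomorphic over $X$; the isomorphism is then unique. Models can be pulled back by smooth morphisms of pairs. The product of two models is $Y\times Y'$, endowed with the sums of the inverse images of the divisors. A pair with $Z=\emptyset$ has only one model.

\parag{The orbifold of a model} Condition ii) provides smooth charts $M\to Y$ whose ramification is prescribed by $\Delta$. For two charts, the normalization of $M\times_YM'$ is \'etale over $M$ and $M'$, by Abhyankar's lemma and purity of the branch locus. So the charts are an atlas of a smooth separated Deligne--Mumford stack $\mathcal{Y}$ with coarse space $Y$, locally isomorphic to $[\C^n/\Gamma]$. This construction is standard; see [V.89] and [G-S.17].

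The stack $\mathcal{Y}$ is proper over $X$ and coincides with $X$ outside $Z$. The inverse image of $Z$ is a normal crossings divisor. The charts show that $\mathcal{Y}$ commutes with smooth pull-backs and with products of models.

\begin{lemma}\label{ideals}
Given finitely many models, there are integers $a,b>0$ such that each of them is determined by the two ideals
\begin{equation*}
\pi_*\cO_Y(-a\Lambda)\qquad{\rm and}\qquad \pi_*\cO_Y(-a\Lambda-b\Delta).\tag{1}
\end{equation*}
The same integers work for their \'etale pull-backs and their products. The ideals $(1)$ commute with \'etale pull-back, and those of a product are the $\boxtimes$-products of those of the factors. Finally, models satisfy descent for \'etale coverings.
\end{lemma}

\parag{Proof} As $Y$ has quotient singularities, we can choose $b$ with $b\Delta$ Cartier. Then choose $a$ such that $a\Lambda$ is Cartier and both line bundles in $(1)$ are $\pi$-generated. Their direct images are ideals because $X$ is normal.

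Since $-\Lambda$ is ample, $Y$ is the normalized blow-up of the first ideal. The inverse images of the two ideals on $Y$ then give $\Lambda$ and $\Delta$. The compatibilities follow from flat base change and the K\"unneth formula.

For descent, take a finite subcovering, descend the two ideals, and recover $(Y,\Delta,\Lambda)$ from them. The conditions of Definition \ref{model} are \'etale local on $X$.\fin

We shall use Artin's approximation theorem in the following form.

\begin{lemma}\label{artin}
Let $Z\subset X$ and $Z'\subset X'$ be closed subsets of varieties. Let $\theta:\widehat{\cO}_{X',x'}\to\widehat{\cO}_{X,x}$ be an isomorphism of $\C$-algebras which takes the reduced ideal of $Z'$ onto that of $Z$. For each $N\geq2$ there is a common \'etale neighbourhood of $x$ and $x'$, on which $Z$ and $Z'$ have the same inverse image, and which induces an isomorphism congruent to $\theta$ modulo $\fm^N$.
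\end{lemma}

\parag{Proof} We argue as in [A.69, Corollary 2.6]. A morphism sending the first ideal into the second is a solution of a finite polynomial system. By [A.69, Theorem 1.10], the formal solution $\theta$ is congruent modulo $\fm^N$ to a solution $\theta'$ in the henselization.

The endomorphism $\theta^{-1}\theta'$ is surjective, since it is so on the cotangent space. A surjective endomorphism of a noetherian ring is bijective, and if it maps an ideal into itself it maps it onto itself. So $\theta'$ defines an \'etale map with the required properties.\fin

\section{Canonical extension of orbifold models}

\begin{thm}\label{extension}
Let $(X,Z)$ be a pair, $U$ an open set containing $X\setminus Z$, and $\fM$ a model of $(U,Z\cap U)$. One can attach to these data a model of $(X,Z)$ which restricts to $\fM$, in a way which commutes with all \'etale morphisms $X'\to X$.
\end{thm}

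\parag{Preliminaries} Put $G:=GL_n(\C)$. Let $P$ be an irreducible $G$-variety with a good quotient $q:P\to Y$; this means that $q$ is affine and invariant, and that $(q_*\cO_P)^G=\cO_Y$. Let $\fc$ be a non-zero invariant ideal on $P$, and put $\fc_m:=(q_*\fc^m)^G$.

The {\bf saturated blow-up} of $\fc$ is the open subset $P'$ of the blow-up of $\fc$ where some local section of some $\fc_m$, $m>0$, generates the inverse image of $\fc^m$. It has the good quotient $Y':=\Proj\bigoplus_m\fc_m$. For $m$ sufficiently divisible, $Y'$ is the blow-up of $\fc_m$. Its exceptional Cartier divisor, divided by $m$, does not depend on $m$. We call it the exceptional $\mathbb{Q}$-divisor of the step. Its opposite is ample over $Y$.

We need three known results. In the first two, ``commutes'' is understood up to the omission of steps with empty centre.
\begin{itemize}
\item {\bf Reduction of stabilizers} ([E-R.21, Theorem 2.11], applied to $[P/G]$). Assume that over a non-empty open set $Y_0\subset Y$ the stabilizers are finite, so that all points there are properly stable. There is a canonical finite sequence of saturated blow-ups, with centres not meeting the inverse image of $Y_0$, after which all stabilizers are finite. It commutes with \'etale base change on $Y$. The variety $P$ may be singular.
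\item {\bf Resolution and principalization} ([K.07, Theorems 3.35 and 3.36]; see also [B-M.08]). A variety is made smooth by a canonical sequence of blow-ups with centres over its singular locus. A non-zero ideal on a smooth irreducible variety is made the ideal of a divisor with simple normal crossings support by a canonical sequence of smooth blow-ups with centres over its zero set. Both sequences commute with smooth morphisms. In particular their centres are invariant under an algebraic group acting on the data.
\item {\bf Luna's slice theorem} ([L.73]). Assume that $P$ is smooth and that all stabilizers are finite. Let $p\in P$ have stabilizer $\Gamma$. There is a smooth connected $\Gamma$-stable affine subvariety $M\ni p$ such that $M/\Gamma\to Y$ is \'etale and $G\times^\Gamma M\simeq P\times_Y(M/\Gamma)$.
\end{itemize}

None of these procedures is told about the normal crossings divisor that we want to keep. The next lemma shows that the stabilizers can keep it for us.

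\begin{lemma}\label{seven}
Let a finite group $\Gamma$ act faithfully on a smooth connected variety $M$, fixing a point $p$. Let $H_1,\dots,H_r,E_1,\dots,E_e$ be distinct prime divisors through $p$. Assume that
\begin{enumerate}[i)]
\item each $H_i$ is fixed pointwise by an element $s_i\in\Gamma$ of order $7$;
\item the $E_j$ are $\Gamma$-stable and their sum has simple normal crossings.
\end{enumerate}
Then $\sum H_i+\sum E_j$ has simple normal crossings at $p$.
\end{lemma}

\parag{Proof} Linearize the action at $p$ and choose an invariant hermitian product on $T_pM$. Then $s_i$ is a reflection with mirror $H_i$. Let $v_i$ be a normal vector to this mirror.

For $i\neq k$, the plane $W$ spanned by $v_i$ and $v_k$ is stable under $s_i$ and $s_k$, and both have order $7$ in $PGL(W)$. A finite subgroup of $PGL_2(\C)$ with an element of order $7$ is cyclic or dihedral. All its elements of order $7$ have the same two fixed points. So $s_i$ and $s_k$ have the same eigenlines in $W$, which gives $v_i\perp v_k$.

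A normal vector $w_j$ to $E_j$ is an eigenvector of $s_i$, so it is parallel or orthogonal to $v_i$. If it were parallel, $s_i$ would act trivially on $T_pE_j$, hence on $E_j$, and we would get $E_j=H_i$. So the $v_i$ are orthogonal to each other and to the $w_j$. As the $w_j$ are linearly independent, the whole family is.\fin

\parag{Proof of Theorem \ref{extension}} Write $\fM=(Y,\Delta,\Lambda)$ and let $D$ be the support of $\Delta$. We first construct a germ of model $\fM_x$ at every point $x$ of $X$, closed or not. For $x\in U$ it is the germ of $\fM$.

So let $x\notin U$. We shrink $X$ around $x$ whenever needed, and we assume it irreducible of dimension $n$. In Steps 1 to 3, ``the least integer'' with a given property means the least positive integer for which the property holds over {\em some} Zariski neighbourhood of $x$.

\parag{Step 1} We extend the coarse space. Take the least integer $N$ such that, over $U$, the divisor $N\Lambda$ is Cartier and $\cO_Y(-N\Lambda)$ is $\pi$-generated. The ideal $\pi_*\cO_Y(-N\Lambda)$ defines a subscheme of $U$. Let $Y_1\to X$ be the normalized blow-up of its scheme-theoretic closure. Let $\Lambda_1$ be the exceptional Cartier divisor divided by $N$. Then $-\Lambda_1$ is ample over $X$, and $(Y_1,\Lambda_1)$ restricts to $(Y,\Lambda)$ over $U$.

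\parag{Step 2} We extend a frame bundle. Note first that $(Y,7\Delta,\Lambda)$ is also a model. Indeed, in a chart $\C^n/\Gamma$ the group permutes the lines $\C x_1,\dots,\C x_r$, and we may assume that it preserves the span of the other coordinates. Put $x_i=u_i^7$ for $i\leq r$, and replace $\Gamma$ by the group of all lifts of its elements. This is the root construction along a normal crossings divisor, as in [M-O.05].

Let $F$ be the bundle of tangent frames of the orbifold of $(Y,7\Delta,\Lambda)$. A finite group acting faithfully on a connected manifold acts freely on its frames. So $F$ is a smooth irreducible $G$-variety with good quotient $Y$, and its stabilizers are those of the orbifold. They are finite, and trivial outside $D$. Over a general point of a component of $\Delta$ with coefficient $m$, they are cyclic of order $7m$.

Let $Y^\circ\subset Y_1$ be the union of $Y$ and of the smooth part of $Y_1\setminus\overline{D}$. Its complement has codimension at least $2$. Glue $F$ with the ordinary frame bundle of the second open set. We get a $G$-variety affine over $Y^\circ$, with sheaf of algebras $\cF=\bigoplus_{i\geq0}\cF_i$. Here the $\cF_i$ are the isotypic components, for a numbering of the irreducible representations of $G$ fixed once and for all, with $\cF_0=\cO_{Y^\circ}$.

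Each $\cF_i$ is coherent and torsion free. As $Y_1$ is normal, its direct image by $j:Y^\circ\hookrightarrow Y_1$ is coherent. Take the least integer $N$ such that $\cF_0,\dots,\cF_N$ generate $\cF$ over $Y$. Let $\mathcal{A}\subset j_*\cF$ be the subalgebra generated by $j_*\cF_0,\dots,j_*\cF_N$, and put $P_1:=\Spec\mathcal{A}$. This is an irreducible $G$-variety with good quotient $Y_1$, and its part over $U$ is $F$.

\parag{Step 3} Apply the reduction of stabilizers to $P_1$. Resolve the result, and then principalize the reduced ideal of the complement of $F$. All centres are invariant and disjoint from $F$. In the last two sequences we keep at each step only the open subset given by the saturated blow-up, and we restrict the later centres to it. We omit the steps whose centre is empty over a neighbourhood of $x$.

We obtain saturated blow-ups $P_\ell\to\dots\to P_1$ with quotients $Y_\ell\to\dots\to Y_1$, which change nothing over $U$. The variety $P_\ell$ is smooth with finite stabilizers, so $Y_\ell$ is normal and is a geometric quotient. The set $E:=P_\ell\setminus F$ is a simple normal crossings divisor. Its components are invariant because $G$ is connected.

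Define $\Lambda_{i+1}$ on $Y_{i+1}$ as the inverse image of $\Lambda_i$ plus $1/N$ times the exceptional $\mathbb{Q}$-divisor. Here $N$ is the least integer making $-\Lambda_{i+1}$ ample over $X$.

\parag{Step 4} We show that $Y_\ell$ carries a model. Let $M$ be a slice at a point $p\in P_\ell$, with group $\Gamma$. The inverse image of $Z$ in $M$ is the union of $E\cap M$ and of the closure of the divisor lying over $D$. The group acts freely outside this set.

Let $E_1,\dots,E_e$ and $H_1,\dots,H_r$ be the components through $p$ of these two divisors. Each $E_j$ is the only component through $p$ of a smooth $\Gamma$-stable divisor, so it is $\Gamma$-stable. By Step 2, the subgroup fixing $H_i$ pointwise has order divisible by $7$. So Lemma \ref{seven} applies.

In each $\Gamma$-orbit of these components choose one, take an equation for it which is semi-invariant under its stabilizer, and translate this equation by $\Gamma$. Complete the equations obtained by a $\Gamma$-stable space of functions. We get \'etale coordinates at $p$ in which $\Gamma$ is linear, $H_i=\{x_i=0\}$ and $E_j=\{x_{r+j}=0\}$. The group permutes the lines $\C x_1,\dots,\C x_r$ and preserves the span of the other coordinates.

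The reflection $s_i$ multiplies $x_i$ by a root of unity and fixes the other coordinates. So the $s_i$ generate a normal subgroup $\Gamma_0\simeq\mu_7^r$, and $\Gamma/\Gamma_0$ acts linearly on
$$\C^n/\Gamma_0=\Spec\C[x_1^7,\dots,x_r^7,x_{r+1},\dots,x_n],$$
freely outside the boundary. This is a chart as in Definition \ref{model}.

Its ramification indices are the coefficients of the following divisor $\Delta_\ell$, which does not depend on the chart. It is the closure of $\Delta$, plus the images of the components of $E$, each counted with the order of its generic stabilizer. We let $\fM_x$ be the germ at $x$ of the model $(Y_\ell,\Delta_\ell,\Lambda_\ell)$, which agrees with $\fM$ over $U$.

\parag{Step 5} It remains to glue, although the integers chosen depend on $x$. Let $f:X'\to X$ be \'etale, with $f(x')=x$. All the operations above commute with $f$. As $f$ is open and flat, each property used to choose an integer, or to omit a step, holds near $x$ if and only if it holds near $x'$. Hence
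\begin{equation*}
(f^*\fM)_{x'}=f^*(\fM_x).\tag{2}
\end{equation*}

Let $U^+$ be the union of the open sets $V$ which carry a model whose germ at every point $y\in V$, closed or not, is $\fM_y$. These models glue to a model $\fM^+$ on $U^+\supset U$, which extends $\fM$.

The formation of $(U^+,\fM^+)$ commutes with $f$. Indeed, $(2)$ gives $f^{-1}(U^+)\subset(f^{-1}U)^+$. Conversely, let $x'\in(f^{-1}U)^+$, and let $\mathfrak{N}$ represent $\fM_x$. Then $f^*\mathfrak{N}$ has germ $f^*(\fM_{f(y')})$ at all points $y'$ near $x'$. Since $f$ is open and flat, $\mathfrak{N}$ has germ $\fM_y$ at all points $y$ near $x$.

Finally, $U^+$ contains every generic point $\eta$ of $X\setminus U$. To see this, choose a neighbourhood $V$ of $\eta$ such that $V\setminus U$ is irreducible and all the choices made for $\eta$ are valid over $V$. Let $y\in V\setminus U$. Then $V$ is a neighbourhood of $y$, and every neighbourhood of $y$ is a neighbourhood of $\eta$. So, one after the other, the least integers and the omitted steps are the same for $y$ and for $\eta$. Thus the model built for $\eta$ has germ $\fM_y$ at $y$.

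Now repeat the operation $(U,\fM)\mapsto(U^+,\fM^+)$. As $X$ is noetherian, we reach $U=X$ after finitely many rounds, and further rounds change nothing. Each round commutes with \'etale morphisms, so the result does too.\fin

\section{Products of marked local rings}

This section compares two ways of writing a germ of pair as a product. Without a boundary, unique factorization is proved in [E.76] for reduced irreducible analytic germs, and in [H-M.90] for formal and algebraic germs. We need a boundary, and we need to follow ideals inside the product, so we give complete proofs.

\begin{defn}\label{marked}
A {\bf marked ring} is a complete noetherian local $\C$-algebra $(A,\fm)$ with residue field $\C$, together with a finite set of non-zero proper ideals, called marks. A $\C$-derivation of $A$ is {\bf logarithmic} if it preserves each mark. An ideal is {\bf stable} if all logarithmic derivations preserve it. We call $A$ {\bf anchored} if $\fm$ is stable.

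A {\bf decomposition} of $A$ is an equality $A=A_1\ho\cdots\ho A_r$, with complete local subalgebras $A_i$, such that each mark is generated by an ideal of one of the $A_i$.
\end{defn}

\parag{Notations} For a decomposition, $e_i:A\to A_i$ is the retraction which kills the maximal ideals of the other factors. A mark $I$ comes from exactly one factor, namely the one with $e_i(I)\neq0$, and then $I=e_i(I)A$. These ideals $e_i(I)$ are the marks of $A_i$. We write $\ft(A_i)\subset\fm/\fm^2$ for the cotangent space of $A_i$. For a second decomposition, with factors $B_j$, the retractions are written $f_j$.

\begin{lemma}\label{stable}
Let $A=A_1\ho A'$ be a decomposition. If $J\subset A_1$ is stable, so is $JA$. The ring $A$ is anchored if and only if both factors are.
\end{lemma}

\parag{Proof} Let $\delta$ be a logarithmic derivation of $A$ and $\lambda$ a continuous linear form on $A'$. The restriction of $(1\ho\lambda)\circ\delta$ to $A_1$ is a logarithmic derivation of $A_1$, so it preserves $J$. This holds for all $\lambda$, so $\delta(J)\subset JA$.

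Applied to the maximal ideals, this shows that a product of anchored rings is anchored. Conversely, a logarithmic derivation of one factor, extended by zero on the other, is logarithmic on $A$.\fin

\begin{lemma}\label{exchange}
Let $A=A_1\ho A'=B_1\ho B'$ be two decompositions with $\ft(A_1)=\ft(B_1)$. Then $e_1$ induces an isomorphism of marked rings $\theta:B_1\to A_1$, and
$$JA=\theta(J)A\qquad\text{for every stable ideal }J\subset B_1.$$
\end{lemma}

\parag{Proof} The maps $e_1:B_1\to A_1$ and $f_1:A_1\to B_1$ are surjective, since they are so on cotangent spaces. Their composites are surjective endomorphisms of noetherian rings, so both maps are bijective. It follows that a mark of $A$ coming from $B_1$ is not killed by $e_1$, so it comes from $A_1$, and conversely. Thus $\theta$ matches the marks.

Let $\sigma$ be the continuous $A'$-algebra endomorphism of $A$ which is equal to $\theta^{-1}:A_1\to B_1\subset A$ on $A_1$. It preserves each mark. Put $\fn:=\ker e_1=\fm_{A'}A$. As $e_1\sigma=e_1$, the $A'$-linear map $\sigma-1$ sends $\fn^k$ into $\fn^{k+1}$ for all $k\geq0$. So $\delta:=\log\sigma$ converges, it is a logarithmic derivation, and $\sigma=\exp\delta$.

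By Lemma \ref{stable}, $\delta$ preserves $\theta(J)A$, and so do $\sigma$ and $\sigma^{-1}$. Therefore $JA=\sigma(\theta(J)A)=\theta(J)A$.\fin

\begin{prop}\label{refine}
Let $A=A_1\ho\cdots\ho A_r=B_1\ho\cdots\ho B_s$ be two decompositions of an anchored ring. There are decompositions $A_i=C_{i1}\ho\cdots\ho C_{is}$ such that:
\begin{enumerate}
\item $\ft(C_{ij})=\ft(A_i)\cap\ft(B_j)$;
\item $C_{ij}$ maps isomorphically onto $A/(\ker e_i+\ker f_j)$.
\end{enumerate}
\end{prop}

\parag{Proof} There are three steps.

\parag{Step 1} We prove that the $e_i$ and the $f_j$ commute on $\fm/\fm^2$. It suffices to show that $f_j$ preserves each $\ft(A_i)$. Write $A=A_i\ho A'=B_j\ho B'$.

Let $v$ be a linear form on $\fm/\fm^2$ vanishing on $\ft(A_i)$, seen as a derivation $A'\to\C$. Then $\partial:=1\ho v$ is a derivation $A\to A_i$, where $A_i$ is an $A$-module through $e_i$. Let $\partial':A\to A_i$ be the derivation equal to $\partial$ on $B_j$ and to $0$ on $B'$.

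Let $\fp$ be a mark of $A_i$. We have $\partial(\fp A)\subset\fp$. The ideal $\fp A$ is generated by elements of $B_j$ or by elements of $B'$, so we also have $\partial'(\fp A)\subset\fp$. Hence $\partial'$ restricts to a logarithmic derivation of $A_i$, which preserves the maximal ideal by Lemma \ref{stable}. The linear form induced by $\partial'$ on $\fm/\fm^2$ is $v\circ f_j$. So $v\circ f_j$ vanishes on $\ft(A_i)$ for every such $v$, as required.

\parag{Step 2} Let $\varphi$ be the endomorphism $e_if_j$ of $A_i$. By Fitting's lemma, each $A_i/\fm_{A_i}^N$ is the direct sum of the kernel and of the image of a large power of $\varphi$. The first is an ideal and the second a subalgebra. In the limit over $N$ we get a complete local subalgebra $C_{ij}\subset A_i$ and a retraction $\varepsilon_{ij}:A_i\to C_{ij}$. Step 1 gives assertion 1.

Consider the homomorphisms
$$C_{i1}\ho\cdots\ho C_{is}\longrightarrow A_i\subset B_1\ho\cdots\ho B_s\longrightarrow C_{i1}\ho\cdots\ho C_{is}.$$
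The first is multiplication, and the last is the tensor product of the maps $\varepsilon_{ij}e_i:B_j\to C_{ij}$. By Step 1, the first map and the composite are surjective on cotangent spaces, hence surjective. So the composite is bijective, and the first map is an isomorphism.

Let $\fp$ be a mark of $A_i$, and write $\fp A=\fq A$ with $\fq$ a mark of some $B_j$. Then $f_j(\fp)$ generates $\fq$ and $e_i(\fq)$ generates $\fp$. So $\varphi(\fp)A_i=\fp$ for $\varphi=e_if_j$. Modulo $\fm_{A_i}^N$, the space $\varepsilon_{ij}(\fp)$ is the image of $\fp$ by a large power of $\varphi$, so it generates $\fp$. By Krull's intersection theorem $\fp=\varepsilon_{ij}(\fp)A_i$. We therefore have a decomposition of marked rings.

\parag{Step 3} In the same way we get decompositions $B_j=C'_{1j}\ho\cdots\ho C'_{rj}$ with $\ft(C'_{ij})=\ft(C_{ij})$. All these factors are anchored. By Lemma \ref{exchange}, the maximal ideals of $C_{ij}$ and $C'_{ij}$ generate the same ideal $\fn_{ij}$ of $A$. So $\ker e_i+\ker f_j$ is the sum of the $\fn_{kl}$ with $(k,l)\neq(i,j)$. This is assertion 2.\fin

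We return to geometry. The marked ring of a pair $(X,Z)$ at a point $x$ is the domain $\widehat{\cO}_{X,x}$, marked by the prime ideals of the branches of $Z$. A product of pairs gives a decomposition, since a product of irreducible germs is irreducible. A germ of positive dimension is {\bf indecomposable} if it is not, \'etale locally, a product of two pairs of positive dimension.

\parag{Remark} Suppose that the marked ring of a germ has a decomposition whose factors are {\em algebraic}. By this we mean that each factor is the completed local ring of a scheme $X_i$ of finite type, and that its marks together cut out the completion of a closed subset $Z_i$. Then the germ is \'etale locally the product of the $(X_i,Z_i)$, and these are pairs.

Indeed, the $X_i$ are normal near the points considered, by faithful flatness, and the $Z_i$ are nowhere dense there. Lemma \ref{artin} gives the \'etale isomorphism. Finally $X_i\setminus Z_i$ is smooth near the point, because the product is smooth outside its boundary.

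\begin{cor}\label{germs}
\begin{enumerate}
\item An indecomposable germ is a germ of $(\A^1,\emptyset)$ or has an anchored marked ring.
\item Let $V\to P_1\times\dots\times P_r$ and $V\to Q_1\times\dots\times Q_s$ be \'etale morphisms of pairs, and let $v\in V$. Assume that the germs of all the factors at the images of $v$ are indecomposable, with anchored marked rings $A_i$ and $B_j$. Then $r=s$ and, after renumbering, $\ft(A_i)=\ft(B_i)$ for all $i$.
\end{enumerate}
\end{cor}

\parag{Proof} Assume that the marked ring $A$ of a germ is not anchored. There are a regular function $t$ vanishing at the point and a logarithmic derivation $\delta$ with $\delta t=1$. As in Zariski's lemma [Z.65, Lemma 4], the map
$$g\longmapsto\sum_{k\geq0}\,(\delta^kg\bmod t)\,T^k/k!$$
is an isomorphism $A\to(A/t)[[T]]$ which turns $\delta$ into $\partial/\partial T$. An ideal preserved by $\partial/\partial T$ is generated by an ideal of $A/t$. By the remark, the germ is the product of its slice $\{t=0\}$ and of $(\A^1,\emptyset)$. This gives assertion 1.

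For assertion 2, replace $V$ by an \'etale neighbourhood of $v$ in which the components of the boundary are analytically irreducible at $v$. The ring $\widehat{\cO}_{V,v}$ is anchored by Lemma \ref{stable}, so Proposition \ref{refine} applies.

The ideal $\ker e_i+\ker f_j$ defines the intersection of the fibres through $v$ of the maps to $\prod_{k\neq i}P_k$ and to $\prod_{l\neq j}Q_l$. So $C_{ij}$ is the completed local ring of a subscheme of $V$, and its marks are the traces of some components of the boundary. Thus the $C_{ij}$ are algebraic. They are domains, so they have positive dimension unless they are equal to $\C$.

By the remark and indecomposability, for each $i$ there is exactly one $j$ with $\ft(A_i)\cap\ft(B_j)\neq0$. The same holds with $i$ and $j$ exchanged. As $\fm/\fm^2$ is the direct sum of these intersections, the assertion follows.\fin

\section{The product rule for logarithmic resolution}

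We can now answer the question of the introduction.

\begin{thm}\label{main}
Let $X$ be a variety and $I$ a coherent ideal whose zero set $V(I)$ is nowhere dense. One can attach to all such data a smooth separated Deligne--Mumford stack $\cL(X,I)$, proper over $X$, with the following properties.
\begin{enumerate}
\item The inverse image of $\Sing X\cup V(I)$ is a normal crossings divisor, and $I$ becomes invertible. The coarse space is a variety projective over $X$.
\item $\cL(X,I)\to X$ is an isomorphism over the open set where $X$ is smooth and $I$ is \'etale locally generated by a monomial (possibly $1$) in a system of coordinates.
\item For every smooth morphism $X'\to X$ we have
$$\cL(X',I\cO_{X'})\simeq\cL(X,I)\times_XX'\qquad\text{over }X'.$$
\item For all $(X,I)$ and $(X',I')$ we have
$$\cL(X\times X',I\boxtimes I')\simeq\cL(X,I)\times\cL(X',I')\qquad\text{over }X\times X'.$$
\end{enumerate}
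\end{thm}

Two morphisms from a normal Deligne--Mumford stack to a separated one which are isomorphic on a dense open set are isomorphic, and the isomorphism extends uniquely [F-M-N.10, Proposition A.1]. So the isomorphisms in 3 and 4 are essentially unique. In particular they respect associativity and the exchange of the factors.

We prove a stronger statement, in which the polarization also obeys the product rule.

\begin{thm}\label{precise}{\bf [Precise formulation]}
One can attach to every pair $P$ a model $L(P)$ in such a way that
$$L(P')=f^*L(P)\qquad{\rm and}\qquad L(P\times Q)=L(P)\times L(Q)$$
for every smooth morphism of pairs $f:P'\to P$ and every pair $Q$. Moreover the orbifold of $L(\A^1,\{0\})$ is $\A^1$.
\end{thm}

Call $(H_d)$ the following statement: $L$ is defined on the pairs of dimension at most $d$, it commutes with \'etale morphisms, and it obeys the product rule when $\dim P+\dim Q\leq d$. The induction on $d$ rests on the next proposition.

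\begin{prop}\label{agree}
Assume $(H_{d-1})$. Let $V\to P_1\times\dots\times P_r$ and $V\to Q_1\times\dots\times Q_s$ be \'etale morphisms of pairs, all factors having dimension at most $d-1$. Then the models $\prod L(P_i)$ and $\prod L(Q_j)$ have the same pull-back to $V$.
\end{prop}

\parag{Proof} The question is \'etale local near a point $v\in V$. If the germ of a factor is a product, $(H_{d-1})$ allows us to replace it by its two factors. We may therefore assume that all the germs are indecomposable.

Choose $a,b$ as in Lemma \ref{ideals} for the models of the factors, and fix one of the two ideals $(1)$. Write $J_i\subset A_i$ and $K_j\subset B_j$ for its completions in the marked rings of $P_i$ and $Q_j$. With $A:=\widehat{\cO}_{V,v}$, we have to prove
\begin{equation*}
J_1\cdots J_r\,A=K_1\cdots K_s\,A.\tag{3}
\end{equation*}

Observe first that any isomorphism between two of these marked rings, and any automorphism of one of them, respects the chosen ideals. This is true modulo every power of the maximal ideal, by Lemma \ref{artin} and the \'etale functoriality in $(H_{d-1})$. So it is true.

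Next, if $B_j$ is anchored then $K_j$ is stable. Indeed, a logarithmic derivation $\delta$ then acts on each $B_j/\fm_{B_j}^N$. So $\exp(t\delta)$ is an automorphism of the marked ring for all $t\in\C$. It preserves $K_j$, and we differentiate at $t=0$.

We now remove the factors $(\A^1,\emptyset)$, whose ideals are trivial. By Corollary \ref{germs} we can write
$$A=A^0[[t_1,\dots,t_k]]=B^0[[u_1,\dots,u_l]],$$
where $A^0$ and $B^0$ are the products of the anchored factors. By Lemma \ref{stable}, both $\ft(A^0)$ and $\ft(B^0)$ consist of the classes of those $g\in\fm$ with $\delta g\in\fm$ for every logarithmic derivation $\delta$. So they are equal.

The product $K\subset B^0$ of the $K_j$ is stable, again by Lemma \ref{stable}. Lemma \ref{exchange} gives an isomorphism $\theta:B^0\to A^0=A/(t_1,\dots,t_k)$ with $KA=\theta(K)A$. Hence it is enough to prove $(3)$ on the slice $\{t_1=\dots=t_k=0\}$ of $V$. Near $v$ this slice is \'etale over both products of anchored factors, because $\theta$ is an isomorphism.

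So we may assume that all the factors are anchored. Corollary \ref{germs} gives $r=s$ and $\ft(A_i)=\ft(B_i)$. Lemma \ref{exchange} gives isomorphisms of marked rings $\theta_i:B_i\to A_i$ with $K_iA=\theta_i(K_i)A$. By the first observation $\theta_i(K_i)=J_i$, and $(3)$ follows.\fin

\parag{Proof of Theorem \ref{precise}} The statement $(H_0)$ is trivial. Assume $(H_{d-1})$, and keep the models already defined. We treat the connected components of a pair separately, so let $(X,Z)$ have pure dimension $d$.

Consider all diagrams of \'etale morphisms of pairs
$$(X,Z)\longleftarrow V\longrightarrow P\times Q$$
where $P$ and $Q$ are connected of positive dimension. Let $U$ be the union of $X\setminus Z$ and of the images of these $V$. It is open, and its formation commutes with \'etale morphisms.

Each $V$ carries the pull-back of $L(P)\times L(Q)$. By Proposition \ref{agree} these models agree on the fibre products $V\times_XV'$. By Lemma \ref{ideals} they descend, together with the trivial model of $X\setminus Z$, to a model over $U$. We define $L(X,Z)$ as its extension given by Theorem \ref{extension}.

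Both operations commute with \'etale morphisms. If $(X,Z)=P\times Q$ with factors of positive dimension, then $U=X$ and $L(X,Z)=L(P)\times L(Q)$. This proves $(H_d)$. So $L$ is defined in all dimensions and obeys the product rule.

A smooth morphism to $P$ is locally an \'etale morphism to $P\times(\A^k,\emptyset)$ followed by the projection. Hence $L$ commutes with smooth morphisms.

It remains to follow the construction for $(\A^1,\{0\})$. Here $U=\A^1\setminus\{0\}$ and $Y^\circ=Y_1=\A^1$. The algebra $\cF$ is $\cO[w,w^{-1}]$. The subalgebra $\mathcal{A}$ is generated by some powers of $w$ and equals $\cF$ over $U$, so it equals $\cF$. Thus $G$ acts freely on $P_1$, hence on $P_\ell$, and the coefficient of $\Delta_\ell$ at the origin is $1$.\fin

\parag{Proof of Theorem \ref{main}} Let $\tilde X\to X$ be the normalized blow-up of $I$, and let $\tilde Z$ be the inverse image of $\Sing X\cup V(I)$. Then $(\tilde X,\tilde Z)$ is a pair, and its formation commutes with smooth morphisms. It also commutes with products. Indeed, the blow-up of $I\boxtimes I'$ is the product of the blow-ups, a product of normal complex varieties is normal, and a point of a product is smooth exactly when both its projections are.

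Let $\cL(X,I)$ be the orbifold of the model $L(\tilde X,\tilde Z)$. Properties 1, 3 and 4 follow from Theorem \ref{precise}. Over the open set in property 2 we have $\tilde X=X$, and the pair is \'etale locally a product of copies of $(\A^1,\{0\})$ and $(\A^1,\emptyset)$. So property 2 follows from the product rule.\fin

\section{Some examples}

The examples below show that the stabilizers in Theorem \ref{main} are forced by the problem, even when $I=\cO_X$.

\parag{Notation} Let $\cR$ be any rule which attaches to each variety $X$ a smooth separated Deligne--Mumford stack $\cR(X)$, proper over $X$. We assume that it coincides with $X$ over the smooth locus, and that the inverse image of $\Sing X$, called the boundary, is a normal crossings divisor. We also assume that $\cR$ commutes with \'etale morphisms and with products.

\begin{thm}\label{nonab}
For any such rule there is an affine variety $X$ of dimension at most $7$ such that $\cR(X)$ has a point with non-abelian stabilizer.
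\end{thm}

\subsection{Twisted squares}

For an affine variety $X$ put
$$X^{[2]}:=(X\times X\times\A^1)/\sigma,\qquad\sigma(x,x',t):=(x',x,-t).$$
The quotient map is an \'etale double covering where $t\neq0$. By base change we get an \'etale morphism
$$h:\cR(X)\times\cR(X)\times\C^*\longrightarrow\cR(X^{[2]})$$
which induces isomorphisms on stabilizers. We have $h\circ\sigma\simeq h$, because this holds on a dense open set.

Fix a point $y$ of $\cR(X)$ and put $c(t):=h(y,y,t)$. By properness, $c(t)$ has a limit $z$ in the coarse space when $t\to0$. An analytic neighbourhood of $z$ has the form $[M/\Gamma_z]$, where $M$ is a ball and $\Gamma_z$ is the stabilizer. It contains $c(t)$ for all $t$ in a small punctured disc.

\begin{lemma}\label{twist}
\begin{enumerate}
\item If $\Gamma_y$ is trivial and $y$ is a smooth point of the boundary, then $\Gamma_z$ is not trivial.
\item If $\Gamma_y$ is not trivial, then $\Gamma_z$ is not abelian.
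\end{enumerate}
\end{lemma}

\parag{Proof} The first assertion is the argument of the pinch point. Assume that $\Gamma_z$ is trivial. We can choose $M$ so that the boundary is a union of coordinate hyperplanes. At $c(t)$ the boundary has two branches, one for each factor $\cR(X)$. The hyperplane containing the first branch is a locally constant function of $t$, hence a constant one. But $c(-t)=c(t)$, and the two branches are exchanged. This is a contradiction.

For the second assertion, assume that $\Gamma_z$ is abelian. The stabilizer of a point of $[M/\Gamma_z]$ embeds in $\Gamma_z$, in general up to conjugation, and here canonically. So we get injective homomorphisms $\iota_t:\Gamma_y\times\Gamma_y\to\Gamma_z$. They are locally constant in $t$, hence constant. The relation $h\circ\sigma\simeq h$ gives $\iota_t(g,1)=\iota_{-t}(1,g)$ for all $g\in\Gamma_y$. This contradicts injectivity.\fin

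\subsection{The case $C:=\{(x,y)\in\C^2\ /\ y^2=x^3\}$}

\parag{Proof of Theorem \ref{nonab}} Take a point of $\cR(C)$ over the cusp. If its stabilizer is not trivial, Lemma \ref{twist} gives a non-abelian stabilizer over the threefold $C^{[2]}$.

Otherwise it is a smooth point of the boundary with trivial stabilizer. The first part of the lemma gives a non-trivial stabilizer over $C^{[2]}$. The second part then gives a non-abelian stabilizer over $(C^{[2]})^{[2]}$, which has dimension $7$.\fin

\parag{Remark} A weighted blow-up of a stack $\mathcal{X}$, or a root stack along a Cartier divisor, is representable over $\mathcal{X}\times B\mathbb{G}_m$. Starting from a variety, a sequence of such operations, blow-ups and normalizations has only subgroups of tori as stabilizers. By Theorem \ref{nonab}, no algorithm made of these operations has the properties of Theorem \ref{main}.

\bigskip

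\parag{References}
\begin{itemize}
\item{[A-T.26]} Abramovich, D. and Temkin, M. {\it Partial desingularization up to normal-crossings in characteristic 0 and 2}, arXiv:2602.15612.
\item{[A-T-W.24]} Abramovich, D., Temkin, M. and W{\l}odarczyk, J. {\it Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024), p. 1557-1587.
\item{[A.69]} Artin, M. {\it Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), p. 23-58.
\item{[B-B-R.22]} Belotto da Silva, A., Bierstone, E. and Ronzon Lavie, R. {\it Partial desingularization}, arXiv:2211.15713.
\item{[B-M.08]} Bierstone, E. and Milman, P. {\it Functoriality in resolution of singularities}, Publ. RIMS 44 (2008), p. 609-639.
\item{[C-D-L-L.24]} Castillo, F., Duarte, D., Leyton-\'Alvarez, M. and Liendo, A. {\it Nash blowup fails to resolve singularities in dimensions four and higher}, arXiv:2409.19767.
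\item{[E-R.21]} Edidin, D. and Rydh, D. {\it Canonical reduction of stabilizers for Artin stacks with good moduli spaces}, Duke Math. J. 170 (2021), p. 827-880.
\item{[E.76]} Ephraim, R. {\it The Cartesian product structure and $C^\infty$ equivalences of singularities}, Trans. Amer. Math. Soc. 224 (1976), p. 299-311.
\item{[F-M-N.10]} Fantechi, B., Mann, E. and Nironi, F. {\it Smooth toric Deligne--Mumford stacks}, J. reine angew. Math. 648 (2010), p. 201-244.
\item{[G-S.17]} Geraschenko, A. and Satriano, M. {\it A ``bottom up'' characterization of smooth Deligne--Mumford stacks}, Int. Math. Res. Not. (2017), p. 6469-6483.
\item{[H-M.90]} Hauser, H. and M\"uller, G. {\it The cancellation property for direct products of analytic space germs}, Math. Ann. 286 (1990), p. 209-223.
\item{[Ki.85]} Kirwan, F. {\it Partial desingularisations of quotients of nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985), p. 41-85.
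\item{[K.07]} Koll\'ar, J. {\it Lectures on resolution of singularities}, Annals of Math. Studies 166, Princeton (2007). Chapter 3 is also arXiv:math/0508332.
\item{[K.08]} Koll\'ar, J. {\it Semi log resolutions}, arXiv:0812.3592.
\item{[Kr.09]} Kresch, A. {\it On the geometry of Deligne--Mumford stacks}, Proc. Sympos. Pure Math. 80, Part 1 (2009), p. 259-271.
\item{[L.73]} Luna, D. {\it Slices \'etales}, M\'em. Soc. Math. France 33 (1973), p. 81-105.
\item{[M-O.05]} Matsuki, K. and Olsson, M. {\it Kawamata--Viehweg vanishing as Kodaira vanishing for stacks}, Math. Res. Lett. 12 (2005), p. 207-217.
\item{[V.89]} Vistoli, A. {\it Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989), p. 613-670.
\item{[W.26]} W{\l}odarczyk, J. {\it Resolution except for the normal-crossing locus and Galois actions}, arXiv:2602.14266.
\item{[Y.06]} Yasuda, T. {\it Flag higher Nash blowups}, arXiv:math/0610396.
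\item{[Z.65]} Zariski, O. {\it Studies in equisingularity I}, Amer. J. Math. 87 (1965), p. 507-536.
\end{itemize}

\end{document}
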